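# Einstein orbifold limits and ε-regularity for maximizing sequences of Yamabe metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed oriented four-manifold with negative Yamabe invariant, and let $g_i$ be metrics of scalar curvature $-12$ whose volumes tend to the infimum. We assume no bound on Ricci curvature, entropy or diameter. We prove that a subsequence splits into a part that collapses and a part that converges, in the sense of Sobolev spaces, to a complete Einstein orbifold. The main step is an ε-regularity theorem. It is proved by cutting $M$ along a $\mu$-bubble and inserting a collar built from three-dimensional Ricci flow with surgery.

## 1. Introduction

A compactness theory pairs a curvature hypothesis with a class of limit spaces. For scalar curvature bounded below and almost Euclidean entropy, Lee, Naber and Neumayer [LNN] found such a pairing: distance functions may degenerate, but Sobolev spaces converge. Their entropy hypothesis lets the Ricci flow run for a definite time. No such hypothesis is available for the sequences arising in Yamabe's variational approach to Einstein metrics. This paper treats those sequences in dimension four.

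Let $M$ be a closed connected oriented four-manifold with Yamabe invariant $\sigma(M)<0$. Each conformal class contains one metric with $R=-12$, and
$$V(M):=\inf\{\operatorname{vol}(g):R_g=-12\}=\sigma(M)^2/144 .$$
A *maximizing sequence* for $\sigma(M)$ is a sequence with $R_{g_i}=-12$ and $\operatorname{vol}(g_i)\to V(M)$. A metric attaining $V(M)$ is Einstein. The problem is whether an Einstein metric can be extracted from a maximizing sequence. Following [LNN], we measure convergence by functions rather than distances.

**Definition 1.1.** Let $X$ be a Riemannian orbifold of finite volume. Sets $U_i\subset(M,g_i)$ *converge to $X$ in the $W^{1,2}$ sense* if there are measurable maps $U_i\to X$ under which the volume measures converge weakly and the following hold.

1. Every sequence $u_i$ bounded in $W^{1,2}\cap L^\infty(M,g_i)$ subconverges strongly in $L^2(U_i)$ to some $u\in W^{1,2}(X)$, with $\int|\nabla u|^2\le\liminf\int|\nabla u_i|^2$.
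2. Every bounded $u\in W^{1,2}(X)$ is such a limit with $\int|\nabla u_i|^2\to\int|\nabla u|^2$.

Sets $A_i$ *collapse* if $\int_{A_i}\min(1,|\det du_i|)\to0$ for all $u_i:M\to\mathbb R^4$ with $|u_i|+|\Delta u_i|\le1$.

### 1.1. Structure of limit spaces

**Theorem 1.2.** *Let $g_i$ be any maximizing sequence on $M$. After passing to a subsequence, there are domains $U_i\subset M$ with $\operatorname{area}(\partial U_i)\to0$ such that:*

1. *$U_i$ converges in the $W^{1,2}$ sense to a complete Einstein orbifold $X$ with $\operatorname{Ric}=-3g$, isolated singular points, and at most countably many components;*
2. *$M\setminus U_i$ collapses.*

If $\operatorname{vol}(M\setminus U_i)\to0$, then $X$ realizes the Yamabe invariant: $\sigma(M)=-12\operatorname{vol}(X)^{1/2}$.

**Remark.** Either part may be empty. We do not prove that the collapsing part has vanishing volume, and we do not treat higher dimensions.

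### 1.2. Main ε-regularity theorem

Section 2 constructs $X$. At that stage each component is only known to be an $\mathrm{RCD}(-3,4)$ space with measure $c_X\mathcal H^4$, for a constant $c_X$. Put $\omega=|S^3|$ and
$$D(p,\rho)=1-\frac{\operatorname{Per}(B_\rho(p))}{c_X\,\omega\sinh^3\rho}.$$
By Bishop–Gromov, $D\ge0$, and $D$ has a representative nondecreasing in $\rho$.

**Theorem 1.3 (ε-regularity).**

1. *We have $c_X=1$. Every tangent cone is $\mathbb R^4/G$, with $G$ finite and acting freely on $S^3$.*
2. *Locally uniformly on the regular set, for small $\rho$,*
$$D(p,\rho)\le C\big(D(p,16\rho)-D(p,\rho)+\rho^2\big).$$
3. *Suppose that the balls $B_{16\rho}(p)$ have $(1+a(\rho))$-bi-Lipschitz Euclidean charts, with $a(\rho)\to0$. Then for each $\epsilon>0$, locally uniformly for small $\rho$,*
$$D(p,\rho)\le\epsilon\big(D(p,16\rho)+\rho^2\big)+a(\rho)^{7/4}.$$

### 1.3. Examples and earlier work

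Thin wells and the drawstrings of [LNN, KX] show why distances are unsuitable here. A more serious difficulty is illustrated by $\mathbb R^2\times C(S^1)$ with cone angle less than $2\pi$. Its curvature is positive but lies on a set of zero capacity. A priori such edges could be dense in $X$, and could hide topology of $M$ at vanishing scales. Then $X$ would be nowhere smooth, and the Ricci flow of $g_i$ could become singular almost at once.

Anderson [An1] proposed to analyze maximizing sequences in dimension three. In dimension four, orbifold limits are known for Einstein metrics [BKN, CT]. Related limit theorems assume a lower Ricci bound [TW] or an immortal Ricci flow [Ba2]. Under scalar curvature hypotheses alone, the closest results concern a limit that is known in advance or assumed smooth [DS, WZ, MY]. Theorem 1.2 applies, for instance, to complex surfaces of general type [Le]. By the recent preprint [OA], it also applies whenever $M$ has positive simplicial volume.

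The proof combines several known ideas. Minimal graphs replace harmonic functions, as in [WZ]. We use Gromov's $\mu$-bubbles [Gr] and Gromov–Lawson handles [GL]. Lin [Li] built metrics of prescribed scalar curvature from the Ricci flow of surfaces. Competitors built from a gradient flow on the link appear in epiperimetric inequalities [ESV].

### 1.4. Further results

**Corollary 1.4.** *Let $g_i$ be a maximizing sequence.*

1. *If $(M,g_i)$ admit uniformly Lipschitz maps of nonzero degree to a fixed closed Riemannian four-manifold, then $X\ne\emptyset$.*
2. *If the $g_i$ are uniformly bi-Lipschitz, then there is a smooth closed Einstein manifold with $\operatorname{Ric}=-3g$ and volume $V(M)$ that is bi-Lipschitz homeomorphic to $M$.*

We use freely the calculus, compactness and volume rigidity theorems for RCD spaces [Gi, AH, DG, BPS].

## 2. Construction of limit spaces

For every metric on $M$,
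$$\min_\phi\int 6|\nabla\phi|^2+R\phi^2+6\phi^4\ \le\ -6V(M).\tag{2.1}$$
The minimum equals $-6\int\phi^4$ and is attained when $\phi^2g$ has $R=-12$.

Limits are taken along a nonprincipal ultrafilter on a countable index set. Call $(M_i,g_i,r_i)$ *almost minimizing* if $\sigma(M_i)<0$, $R_{g_i}=-12$, $r_i\le1$, the volumes are bounded, and
$$\operatorname{vol}(g_i)-V(M_i)=o(r_i^2).$$
We need both $r_i=1$ and $r_i\to0$.

### 2.1. An integral estimate for Ricci curvature

**Proposition 2.1.** *For an almost minimizing sequence there are metrics $\tilde g_i$, functions $f_i$ and cutoffs $0\le\chi_i\le1$ with the following properties. We have $|\tilde g_i-g_i|_{g_i}\to0$ uniformly, $f_i\to0$ uniformly on $\operatorname{supp}\chi_i$, and $\int(1-\chi_i)\to0$. Moreover, with respect to $\tilde g_i$,*
$$\int|\operatorname{Ric}+\nabla^2f_i+3\tilde g_i|e^{-f_i}+\int|\nabla\chi_i|^2+\int_{\operatorname{supp}\chi_i}|\nabla f_i|^2=o(r_i^2).$$

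*Proof.* Drop the index and let $\varepsilon=\operatorname{vol}(g)-V(M)$. Consider the Perelman-type functional
$$\mathcal W(g)=\min_u\int4|\nabla u|^2+Ru^2+6u^2(1+\log u^2).$$
By convexity in $u^2$, the minimizer $u=e^{-f/2}$ is unique and nondegenerate. Hence
$$d\mathcal W(k)=-\int\langle E,k\rangle e^{-f},\qquad E=\operatorname{Ric}+\nabla^2f+3g.$$
If $R=-12$, then $\mathcal W=-6\operatorname{vol}$. For any metric, inserting the minimizer $\phi$ of (2.1) gives
$$\mathcal W+\int2|\nabla\phi|^2+6\phi^2(\phi-1)^2+|2\nabla\phi+\phi\nabla f|^2+6(\phi-u)^2\le-6\int\phi^4\le-6V(M).\tag{2.2}$$

Let $K(g)\ge1$ be least such that the curvature of $Kg$ has $C^{1/2}$ norm at most one. Hölder norms are measured along curves by parallel transport, and local estimates are made on exponential covers, so no injectivity radius enters. Let $\|k\|_g$ be the $C^{2,1/2}$ norm of $Kk$ in the metric $Kg$. Along a path of metrics, $|\frac d{ds}\log K|\le C\|\dot g\|_g$. This Finsler structure on $C^{2,1/2}$ metrics is therefore complete.

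Fix $\eta>0$. Ekeland's principle gives $g'$ within distance $\eta$ of $g$, with $\mathcal W(g')\ge\mathcal W(g)$ and $\|d\mathcal W\|\le C\varepsilon/\eta$. By approximation we may treat $g'$ as smooth. The maximum principle gives $|f|+\phi^2\le CK$. By the Harnack and Schauder estimates, $\nabla f$ and $\nabla\log\phi$ are bounded in $C^{1,1/2}(Kg')$.

Now solve $\partial_tg=-2\operatorname{Ric}-6g$ and $\partial_tf=\Delta f-6f$ from $g'$ for time $\eta/K$. Both $g$ and $f$ change uniformly by $O(\eta)$, and
$$\partial_tE=\Delta_LE-6E.$$
Given $|k|\le1$ at the final time, solve the adjoint equation backward from $ke^{-f}$. Schauder estimates in DeTurck gauge show that its initial value is $k_0e^{-f}$ with $\|k_0\|_{g'}\le C(\eta)$. Thus $\int|E|e^{-f}\le C(\eta)\varepsilon$ at the final time.

Since $|\nabla f|^2$ is a subsolution, the bound $\int\phi^2|\nabla f|^2\le C\varepsilon$ from (2.2) persists. Also by (2.2), $\phi$ and $u$ are close to $1$ outside a set of small volume. Let $\eta\to0$ slowly. Take $\chi=\chi_0((\phi-1)/s)\chi_0(f/s)$, with $\chi_0$ a bump function and $s\to0$ more slowly still. ∎

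### 2.2. The limit Dirichlet form

Rescale the metrics by $r_i^{-2}$, put $\kappa=-3\lim r_i^2$, and use the measures $e^{-f_i}d\operatorname{vol}_{\tilde g_i}$. Let $\mathcal A$ be the algebra of sequences bounded in $L^1\cap L^\infty\cap W^{1,2}$. Call a sequence *null* if it tends to zero in $L^2$. The quotient by null sequences, with the functional $\lim\int$, generates a measure space $(\Xi,m)$.

Weak limits on $\Xi$ are defined by testing against $\mathcal A$. A sequence *converges strongly* if its truncations can be approximated in $L^2$ by elements of $\mathcal A$.

Let $\mathcal E(u)$ be the infimum of $\lim\int|\nabla u_i|^2$ over representatives of $u$. Diagonal arguments show that $\mathcal E$ extends to a Dirichlet form and that the infimum is attained. We call minimizing representatives *optimal*. They are characterized by $\lim\int\langle\nabla u_i,\nabla n_i\rangle=0$ for all null $n_i$.

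The set $\Xi_0=\{\lim\chi_i>0\}$ is invariant. On it, cutoffs of vanishing energy let us ignore the weight and the difference between $g_i$ and $\tilde g_i$.

**Proposition 2.2.**

1. *For optimal sequences, $|\nabla u_i|^2$ is uniformly integrable, and inner products and Jacobians of gradients converge strongly. Smooth functions of optimal sequences are optimal. In particular $\mathcal E$ is strongly local and has a carré du champ $|\nabla u|^2$.*
2. *On $\Xi_0$ the weak Bochner inequality $\mathrm{BE}(\kappa,4)$ holds.*
3. *Sequences bounded in $L^1\cap L^\infty\cap BV$ converge strongly. Total variation is lower semicontinuous, also locally. So is the Dirichlet energy, even if the functions have jumps of total mass $o(1)$.*

*Proof.* *Step 1.* Fix $v\in\mathcal A$ and let $\Lambda=\Lambda_i\to\infty$ slowly. Solve the capillarity equation
$$u-\operatorname{div}_fZ=v,\qquad Z=\nabla u/W,\qquad W=\sqrt{1+\Lambda^{-2}|\nabla u|^2}.$$
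For smooth data a smooth solution exists, by the maximum principle and the interior gradient estimate for graphs. It is bounded in $L^1\cap L^\infty$, and $\int\langle Z,\nabla u\rangle\le C$. We have
$$\operatorname{div}_f(\nabla_ZZ)=\operatorname{tr}(\nabla Z)^2+(\operatorname{Ric}+\nabla^2f)(Z,Z)+Z(\operatorname{div}_fZ),\tag{2.3}$$
and $\operatorname{tr}(\nabla Z)^2\ge W^{-6}|\nabla^2u|^2$. Since $|Z|\le\Lambda$, Proposition 2.1 controls the curvature term. Integrating gives
$$\int_{\{|\nabla u|\le\Lambda\}}|\nabla u|^2+|\nabla^2u|^2\le C.\tag{2.4}$$

Let $\eta_K$ be a cutoff in $|\nabla u|$, equal to $1$ below $K$ and $0$ above $2K$. By pigeonhole there are $K_i\to\infty$, with $K_i\ll\Lambda_i$, such that the part of (2.4) on $\{K_i\le|\nabla u|\le2K_i\}$ tends to zero. Testing the equation with $\eta_{K_i}\psi$, for $\psi\in\mathcal A$, shows that $u\eta_{K_i}$ is optimal and represents $(1-\Delta)^{-1}v$.

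For fixed $K$, we have $\int|\nabla\eta_K|^2\le CK^{-2}$. Comparing energies with truncations of $u\eta_K$ gives uniform integrability. By (2.4), smooth truncations of inner products and Jacobians belong to $\mathcal A$, so they converge strongly. For $\psi\in\mathcal A$ and null $n$,
$$\int\psi\langle\nabla u,\nabla n\rangle=\int\langle\nabla u,\nabla(\psi n)\rangle-\int n\langle\nabla u,\nabla\psi\rangle\to0.$$
This gives the claim about compositions. Resolvents are dense in energy, so (1) follows.

*Step 2.* Test (2.3) with $\psi\,\Phi'(|\nabla u|^2)$, where $\psi\ge0$, $\Phi(0)=0$ and $\Phi'(|\nabla u|^2)=\eta_K$. The term containing $\Phi''$ tends to zero along $K=2^k\to\infty$, by (2.4). On $\Xi_0$ we have $\nabla f\to0$ in $L^2$. For $\psi$ with bounded Laplacian we obtain
$$\tfrac12\int\Delta\psi\,|\nabla u|^2\ge\int\psi\Big(\tfrac14(\Delta u)^2+\kappa|\nabla u|^2+\langle\nabla u,\nabla\Delta u\rangle\Big).$$
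This proves (2) by density. On all of $\Xi$ the same inequality holds without the term $\frac14(\Delta u)^2$. In particular $e^{t\Delta}$ maps bounded functions to functions of bounded gradient.

*Step 3.* For $v$ as in (3), solve $u-\tau\operatorname{div}_fZ=v$ with $\Lambda=1$. Then $\|u-v\|_2^2\le C\tau$, and $\{|\nabla u|>K\}$ has measure at most $C/K$. By (2.3), $u\eta_K\in\mathcal A$. This proves strong convergence.

Lower semicontinuity follows by duality with test fields $Y=\sum\psi^k\nabla u^k$, where $\psi^k,u^k$ are regularized by the heat flow. Approximate $Y$ by $Y_i=\sum\psi_i^kZ_i^k$. Cut it off where $|\nabla u_i^k|$ or $|Y_i|$ exceeds its limiting supremum by $\epsilon$. These cutoffs have bounded energy and vary on sets of vanishing measure. Hence the divergences converge strongly in $L^1$. ∎

### 2.3. Components

**Lemma 2.3.** *Let $A\subset\Xi_0$ have finite positive measure. Suppose that functions with $|\nabla u|\le1$ have uniformly bounded oscillation on $A$. Then the smallest invariant set containing $A$, with its intrinsic distance, is an $\mathrm{RCD}(\kappa,4)$ space.*

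*Proof.* Take a separable sub-$\sigma$-algebra containing $A$ and stable under the heat flow and the carré du champ. Define $d$ by a countable dense family of functions with $|\nabla u|\le1$.

By Gaffney's estimate, $d(\cdot,A)<\infty$ on the invariant set. The reverse logarithmic Sobolev inequality gives $e^\Delta1_A\ge e^{-C(1+d(\cdot,A)^2)}$, so volume growth is at most Gaussian. Functions of bounded gradient are $d$-Lipschitz and generate the $\sigma$-algebra. Under these conditions $\mathrm{BE}(\kappa,4)$ implies $\mathrm{RCD}(\kappa,4)$ [AGS, EKS].

Enlarging the subalgebra increases $d$. Choose it to maximize $\iint\arctan d$ for the product of the finite measures $e^\Delta1_A\,m$. No further enlargement is then possible. ∎

Call such a space a *component*. Its essential dimension is constant [BS]. If that dimension is four, its measure is a constant multiple of $\mathcal H^4$ [BGHZ].

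Now let $r_i=1$. Then $\Xi_0$ carries all the limiting volume. Let $X\subset\Xi_0$ be the essential union of the sets where some four functions have independent gradients.

**Proposition 2.4.** *$X$ is a countable union of four-dimensional components.*

*Proof.* Let $x_i:M\to\mathbb R^4$ be built from resolvents. Choose a cutoff $\eta_i\in\mathcal A$ supported where $|dx_i|\le K$ and $|\det dx_i|\ge1/K$, with $\lim\eta_i=1$ on a set of positive measure.

From a point $y$ with $\eta_i(y)>1/2$, lift the segment from $x_i(y)$ to $x_i(y)+v$, where $|v|\le s$. Lifting preserves $|\det dx_i|\,d\operatorname{vol}$, and $\int|\nabla\eta_i|\le C$. So for small $s$, most lifts stay in $\{\eta_i>0\}$. Their endpoints define measures $\pi_i$ on $M\times M$ of definite mass and bounded density, with
$$\int\big(|u(y)-u(y')|-C\big)_+\,d\pi_i\le C\int(|\nabla u|-1)_+ .$$
A suitable section of the support of the weak limit of $\pi_i$ therefore satisfies Lemma 2.3. This applies inside any invariant subset of $X$ of positive measure. The claim follows by exhaustion. ∎

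## 3. Ricci flow collars

For a four-manifold $\mathcal C$ whose boundary has outward mean curvature $H$, put
$$\mathcal Q_{\mathcal C}(\psi)=\int_{\mathcal C}6|\nabla\psi|^2+R\psi^2+2\int_{\partial\mathcal C}H\psi^2 .$$
This form is conformally covariant and additive under gluing.

Write $R_f=R+2\Delta f-|\nabla f|^2$. Let $(\Sigma,\gamma)$ be a closed oriented three-manifold with functions $f,Q$ such that
$$S:=R_f-6+Q\ge\delta>0,\qquad0\le Q\le C_0,\qquad-3\Delta+R\ge-C_0.\tag{3.1}$$
The last inequality is one of operators, and $\delta\le1$.

### 3.1. Ricci flow with surgery

Run $\partial_t\gamma=-2\operatorname{Ric}+4\gamma$ with surgery on $[0,T]$, where $T\le1$ [Pe, KL]. At a singular time, surgery cuts strong $\bar\delta$-necks with $R\approx\mathsf h^{-2}$. These lie in $\epsilon_0$-horns that start in $\{R\le\varrho^{-2}\}$. Everything discarded has $R\ge\varrho^{-2}$.

We fix $\epsilon_0$ small and take $\mathsf h\le\varrho^2$. The parameters $\bar\delta,\varrho$ are chosen last and may be arbitrarily small. Each cut removes volume at least $c\,\mathsf h^3/\bar\delta$, so $\sum\mathsf h^3\to0$ as $\bar\delta\to0$.

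The following estimates do not depend on the initial metric, provided the surgeries are fine enough [Pe, §§6.3, 6.8, 7.3], [Ba1, §3].

**(P1)** Suppose $\sec\ge-s^{-2}$ on a time-$t$ ball of radius $s\le\bar r(v)\sqrt t$ and volume at least $vs^3$. Then $|\operatorname{Rm}|\le C(v)s^{-2}$ on it. If $s$ is large compared with the surgery scale, this bound holds, without surgeries, back to time $t-c(v)s^2$. Moreover, a ball of maximal radius $s$ with $\sec\ge-s^{-2}$ that has volume at least $vs^3$ satisfies $s\ge c(v)\sqrt t$.

**(P2)** If also $s\le\bar r(v,A)\sqrt t$, and $s$ is large compared with the surgery scale, then $|\operatorname{Rm}|\le C(v,A)s^{-2}$ on the concentric ball of radius $As$.

**Lemma 3.1.** *A solution of $\partial_tu=\Delta u+cu$ can be continued through the surgeries, changing it only within distance $C\mathsf h$ of each cut, so that*
$$|\nabla u|^2\le C(R+C)^{1/2},\qquad|\nabla^2u|\le CR^{3/4}\ \text{ where }R\ge\tfrac12\varrho^{-2}.$$
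*The constant depends on the initial data but not on $\bar\delta$.*

*Proof.* We may take $c=0$ and the unnormalized flow. Between surgeries $|\nabla u|^2$ is a subsolution and $(R+C)^{1/2}$ is a supersolution.

On a strong neck, $R$ doubles during the time interval of the neck. The maximum principle therefore improves the first bound near the center by a factor $2^{-1/2}+o(1)$. Interpolate from $u$ to its spherical average over a length $A\mathsf h$. Then make this axial function constant toward the cap. This multiplies the gradient bound by $1+C/A+o(1)$, so the first estimate survives when $A$ is large.

The second estimate is the parabolic Schauder estimate in a canonical neighborhood. If the neighborhood meets an earlier surgery, apply it from that time, when the modified function has scale-invariant derivative bounds. ∎

Evolve $\partial_tf=\Delta f+4f$ in this way. Evolve $\partial_tQ=\Delta Q+4Q$, multiplying $Q$ by a cutoff at each cut. Then $S=(1+o(1))R$ wherever $R\ge\frac12\varrho^{-2}$, and
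$$(\partial_t-\Delta)S=2|E|^2+4S,\qquad E:=\operatorname{Ric}+\nabla^2f-2\gamma.\tag{3.2}$$
Hence $S\ge\delta$ persists.

For the unnormalized flow, $R+2\Delta u-\frac43|\nabla u|^2$ is a supersolution when $u$ solves the heat equation. So $-3\Delta+R$ stays bounded below. Consequently
$$\frac d{dt}\int Q^4\le C\int Q^4,\qquad\frac d{dt}\operatorname{vol}(\gamma_t)=\int Q-S-|\nabla f|^2.\tag{3.3}$$
Surgeries decrease both integrals on the left.

### 3.2. The collar

**Proposition 3.2.** *Let $N_0$ be large. There is a piecewise smooth $(\mathcal C,\bar g)$, obtained from $\Sigma\times[0,1]$ by attaching 3-handles, with bottom boundary $(\Sigma,\gamma)$ and a product metric near the top. It consists of:*

- *the flow spacetime, with lapse $N=\sqrt{N_0^2+S}$ and unit normal $\nu=(\partial_t-\nabla f)/N$;*
- *a slab at each surgery time;*
- *cylinders over the discarded pieces, and a cylinder of length at least $1/\delta$ over $\Sigma_T$.*

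*There are functions $e,q\ge0$ and a vector field $\mathbf n$, with $|\mathbf n|\le1$, such that for all $\psi$*
$$\mathcal Q_{\mathcal C}(\psi)\ge6\int_\Sigma\psi^2+c\int_{\mathcal C}\big(|\nabla\psi+\psi\mathbf n|^2+e\psi^2\big)-\int_{\mathcal C}q\psi^2.\tag{3.4}$$
*Moreover:*

1. *$\int q^2\to0$ when $\int_\Sigma Q^4\to0$, with $\delta,C_0,N_0$ fixed and $\operatorname{vol}(\Sigma)$ bounded.*
2. *On the spacetime, $\mathbf n=\nu$ and $e\ge S+|E|^2/N^2+|\nabla f|^2$. On the final cylinder, $\mathbf n=\nu$ for length $1/\delta$.*
3. *$|\operatorname{div}\mathbf n|\le C\sqrt e$, up to a measure of arbitrarily small mass. On the slabs and discarded cylinders, $e\ge1$ outside a set of arbitrarily small volume.*
4. *Let $\Sigma^\circ$ be a component of $\Sigma_T$ with $\lambda:=\lambda_1(-4\Delta+R)\in[6,7]$. If the middle term of (3.4) is dropped, one may add*
$$\big(\sqrt{6\lambda}-6-Ce^{-1/\delta}\big)\int_{\Sigma^\circ\times\{\ell\}}\psi^2,\qquad\ell=C/N_0.$$

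*Proof.* *Step 1: an identity.* Consider a foliated region with lapse $N=e^n$, second fundamental form $A$, and $H=\operatorname{tr}A$. For a function $P$ and a tangential field $Y$, put $Z=(H+P)\nu+\nabla n+Y$. From $\bar R=R-2\Delta N/N-2\nu H-H^2-|A|^2$ we get
$$\begin{aligned}\mathcal R&:=\bar R+2\operatorname{div}_{\bar g}Z-\tfrac23|Z|^2\\&=R+2\operatorname{div}Y-|Y|^2-|\nabla n|^2-|A|^2+2\nu P-P^2+\tfrac13(H+P)^2+\tfrac13|\nabla n+Y|^2.\end{aligned}\tag{3.5}$$
Integration by parts gives
$$\mathcal Q(\psi)=\int\mathcal R\psi^2+6|\nabla\psi+\tfrac13\psi Z|^2+2\int_{\rm bottom}P\psi^2-2\int_{\rm top}P\psi^2.\tag{3.6}$$
So $P$ may jump upward between pieces. It suffices to arrange $P\ge3$ at the bottom, $P=0$ at the top, $\mathcal R\ge ce-Q$, and $|Z-3\mathbf n|^2\le Ce$.

*Step 2: the spacetime.* Here $A=-E/N$ and $\operatorname{tr}E=S-Q-\Delta_ff$. Choose
$$P=3+p,\qquad p=\tfrac34(N-N_0),\qquad Y=(1-N^{-1})\nabla f-\tfrac34\nabla n.$$
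By (3.2),
$$2\nu P\ge\tfrac32\Delta_fn+3|\nabla n|^2+\tfrac32|A|^2.$$
Also $-P^2+\frac13(H+P)^2\ge-6-4p-p^2+2H$. In (3.5) the terms $\Delta_fn$ and $\Delta_ff$ cancel, leaving
$$\begin{aligned}\mathcal R\ge{}&S-Q-4p-p^2-\frac{2S}N+\frac12|A|^2+2|\nabla n|^2+\frac2N\langle\nabla f,\nabla n\rangle\\&-\Big|\tfrac34\nabla n+\tfrac1N\nabla f\Big|^2+\tfrac13\Big|\tfrac14\nabla n+(1-\tfrac1N)\nabla f\Big|^2.\end{aligned}$$
We have $p^2\le\frac9{16}S$ and $p\le S/N_0$. For large $N_0$ it follows that $\mathcal R\ge ce-Q$, with
$$e=S+|A|^2+|\nabla f|^2+|\nabla n|^2.$$

*Step 3: surgery.* Stop the flow just before a singular time and insert a slab $\gamma+N^2ds^2$, $0\le s\le1$. Keep $P$ and take $Y=\nabla f$. By (3.5), $\mathcal R\ge c(S+|\nabla f|^2)-Q$ whenever $|\nabla n|^2\le S/100$.

Let $L$ be a large constant. Take $N=L\mathsf h$ on the necks and on the discarded part. Along each horn take a smoothing of
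$$N=L\mathsf h\,\min\{1,\max(2\mathsf h^2R,\ 8\mathsf h^2\varrho^{-2})\}^{20},$$
and extend by a constant, which is $O(\mathsf h^{21})$. This is allowed because $|\nabla R|\le C\epsilon_0R^{3/2}$ on horns. The low-curvature parts of all the slabs thus have arbitrarily small total volume.

Near each cut, $R-\frac23P^2\ge R/2$. So in the first half of the slab we can cut $P$ and $Y$ off to zero on a long central zone of the neck. We cut off $\mathbf n=\nu$ in the same way.

In the second half, replace the product over this zone by a handle. At scale $\mathsf h$ the handle is
$$dz^2+ds^2+F\big(\operatorname{dist}(\cdot,\mathsf U)\big)^2g_{S^2}$$
over the exterior of a U-shaped plane curve $\mathsf U$. Here $F$ is the profile of the standard cap. The curve has small curvature and is vertical near the top edge. The metric is locally close to the product of the cap with a line, so it has positive scalar curvature. It equals the original product near the bottom and sides, and its top consists of two standard caps.

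A perturbation that vanishes with $\bar\delta$ matches this model to the actual neck and surgery cap. The error from stopping just before the singular time is absorbed in the same way, since $S\ge\delta$. At the top, $P$ is at most its value for the restarted flow.

The field $\mathbf n$ jumps back to $\nu$ on a set of volume $C\mathsf h^3$. These jumps are the exceptional measure in (3).

*Step 4: the ends.* Over each capped discarded piece attach a cylinder of length one, along which $P$ and $\mathbf n$ decrease to zero. Since $P\le\sqrt R$ and $R$ is large, we keep $\mathcal R\ge cR$.

Over $\Sigma_T$, first reduce $p$ to zero in length $\ell$, using $p\le S/N_0$. Then keep $P=3$ for length $1/\delta$. Finally reduce $P$ to zero with slope $\delta/10$, taking $\mathbf n=P\nu/3$.

The term $Q$ is absorbed by $ce$ except where $S\le CQ$. Let $q=Q$ there and $q=0$ elsewhere. The lapse is bounded on the support of $q$, so (1) follows from (3.3).

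For (4), stop (3.6) at height $\ell$ over $\Sigma^\circ$. On the rest of that cylinder use $\mathcal Q\ge\int6(\partial_s\psi)^2+\lambda\psi^2$. ∎

## 4. Hypersurfaces near metric spheres

Fix a maximizing sequence, a component of $X$, and a point $p$ in a fixed compact subset of it. Suppose that
$$\delta:=D(p,16\rho)-D(p,\rho)+\rho^2$$
is small. Fix a small $w>0$. We choose $r\in[4\rho,6\rho]$ and rescale distances by $1/r$. Then $R_{g_i}=-2b$, where $b=6r^2$.

Let $d=d(p,\cdot)$. Then $\Delta d=3r\coth(rd)-\mu$ for a measure $\mu\ge0$, and $\mu(\{\frac14\le d\le2\})\le C\delta$. By averaging, choose a generic $r$ with
$$\mu(\{|d-1|\le w\})\le Cw\delta.$$
Put $D=D(p,r)$. We write $o_i(1)$ for quantities tending to zero as $i\to\infty$ with $p,\rho$ fixed.

**Proposition 4.1.** *There is $K=K(w)$ such that, for small $\delta$, there exist the following objects:*

- *metrics $g_i^*=v_i^2g_i$ with $R\ge-2b-o_i(1)$, where $v_i\to1$ boundedly and in $W^{1,2}$;*
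- *bounded functions $h_i$ and $\zeta_i\in[\frac12,2]$;*
- *smooth domains $\Omega_i$ minimizing $\operatorname{Per}(\Omega)-\int_\Omega h_i$ for $g_i^*$.*

*The domains converge to $\Omega$ with $B_1\subset\Omega\subset B_{1+w/3}$. On $\Sigma=\partial\Omega_i$, outside a set of area $o_i(1)$, we have $h_i=3/\zeta_i$ and $\zeta_i\in[1-K\delta,1+w/2]$. The metric*
$$\gamma=(1-K\delta)^2\zeta_i^{-2}g_i^*|_\Sigma$$
*satisfies (3.1), with $C_0$ independent of $i$ and $\int Q^4=o_i(1)$. Moreover*
$$\lim_i\operatorname{vol}(\gamma)\le(1-K\delta)^3\big(c_X\,\omega(1-D)\cosh^3r+Cw\delta\big),\tag{4.1}$$
*where $C$ is independent of $w$.*

*Suppose in addition that $c_X=1$ and that there is a chart as in Theorem 1.3(3). Then there is a bounded $x:\Sigma\to\mathbb R^4$, of mean $O(w+a)$, with*
$$\big(\|dx\|^2-1-C_w(a+\delta)\big)_++\big(1-\delta-|x|^2\big)_+\le\delta^{100}S.\tag{4.2}$$
*Here $\|dx\|$ is the operator norm.*

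*Proof.* *Step 1: the problem in $X$.* Let $s$ be $d$ truncated to $[1-w,1+w]$, with $s=1+w$ off our component. Put
$$\zeta=\frac{\tanh rs}r\big(1+K_1\delta(s-1)\big),\qquad h=\frac3\zeta+k(\zeta).$$
Here $k$ is nonincreasing, vanishes when $|s-1|\le w/2$, and equals $\pm C_1$ at the two ends.

Let $Y=\chi(d)\nabla d$, where $0\le\chi\le1$ equals $1$ on $[\frac12,\frac32]$ and is supported in $[\frac14,2]$. For a large universal $C_1$, the function $\operatorname{div}Y+\chi\mu-h$ is negative for $d<1$ and positive for $d>1$. For $d>1$ it is at least $cK_1\delta\min(d-1,w)$.

Let $\Omega$ minimize $\operatorname{Per}-\int h$. The Gauss–Green formula and submodularity of perimeter give $\Omega\supset B_1$. Comparison with $B_1$ then gives
$$\int_{\partial\Omega}(1-\langle Y,\nu\rangle)+cK_1\delta\int_{\Omega\setminus B_1}\min(d-1,w)\le(\chi\mu)\big(\overline{\Omega\setminus B_1}\big)\le C\delta.\tag{4.3}$$
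Minimizers satisfy volume density estimates [KKLS]. Taking $K_1=Cw^{-5}$, we see that $\Omega$ misses $B_3\setminus B_{1+w/3}$. It has no part outside $B_3$, since $h<0$ there.

The right side of (4.3) thus improves to $Cw\delta$. On $\Omega\setminus B_1$ we have $\operatorname{div}(\zeta^{-3}\nabla d)\le0$. Therefore
$$\int_{\partial\Omega}\zeta^{-3}\le\zeta(1)^{-3}\operatorname{Per}(B_1)+Cw\delta.\tag{4.4}$$

*Step 2: absorbing large gradients.* If there is a chart $z$ centered at $p$, let $x$ be a compactly supported Lipschitz map equal to $z/|z|$ on $\{\frac12\le d\le2\}$. Otherwise omit $x$.

We have $|\nabla\zeta|\le L_1:=1+CK_1\delta$. Also $\|dx\|\le L_2$, for a positive Lipschitz function $L_2$ equal to $(1+C_w(a+\delta))/\zeta$ near $\partial\Omega$. Choose smooth optimal representatives of $\zeta,x,L_2$. By Proposition 2.2,
$$\Pi(\zeta,x):=(|\nabla\zeta|-L_1)_+^2+(\|dx\|-L_2)_+^2$$
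has integral $o_i(1)$. We use a smooth majorant of it in the next equation.

Fix $\Lambda$ large depending on $\delta$. Let $\eta(u)$ be a logarithmic cutoff, equal to $1$ for $u\le2$ and $0$ for $u\ge A$. By sub- and supersolutions, solve
$$-\Delta u+\epsilon_i(u-1)=\Lambda\,\eta(u)^2\Pi\,u,\qquad u\ge1,$$
where $\epsilon_i\to0$ slowly. Testing the equation shows that truncations of $u$ tend to $1$ in $W^{1,2}$.

Let $v$ be a bounded concave nondecreasing function of $u$, equal to $\sqrt u$ for $u\le A$. Then
$$-\Delta v/v\ge\tfrac12\Lambda\eta^2\Pi+\tfrac14|\nabla\log u|^21_{\{u\le A\}}-o_i(1).$$
Replace $\zeta$ by $1+\eta(\zeta-1)$ and $x$ by $\eta x$. For $A$ large, the metric $g^*=v^2g$ and the new functions satisfy
$$R\ge-2b-o_i(1)+\Lambda\Pi(\zeta,x).\tag{4.5}$$

*Step 3: the problem in $M$.* Put $h_i=3/\zeta_i+k(\zeta_i)$ and let $\Omega_i$ be a minimizer. Its boundary is smooth in this dimension. Proposition 2.2(3) gives compactness and lower semicontinuity. Optimal representatives and the coarea formula give recovery sequences. So $\Omega_i$ converges to a minimizer $\Omega$, and the perimeter measures converge. Now (4.1) follows from (4.4).

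Where $k=0$, the stability inequality gives
$$-2\Delta_\Sigma+R_\Sigma\ge R+\tfrac43h^2+2\partial_\nu h\ge R+\zeta^{-2}\big(9-3|\nabla\zeta|^2+3|\nabla^\Sigma\zeta|^2\big).$$
Elsewhere the potential on the right is at least $R-C|\nabla\zeta|$. For $\psi=\zeta^{1/2}u$, conformal covariance gives
$$\int_{\zeta^{-2}g}4|\nabla\psi|^2+R\psi^2=\int_g8|\nabla u|^2+R_\Sigma u^2-|2\nabla u+u\nabla\log\zeta|^2\ge\int_g2|\nabla u|^2+\big(R_\Sigma-3|\nabla^\Sigma\log\zeta|^2\big)u^2.$$
Combine this with (4.5) and choose $K\gg K_1$. In the metric $\gamma$,
$$-4\Delta+R\ge6+2\delta+c\Lambda\Pi-Q,$$
with $Q$ bounded independently of $i$ and supported on a set of area $o_i(1)$. The same computation with $3$ in place of $4$ bounds $-3\Delta+R$ from below.

A first eigenfunction $e^{-f/2}$ now gives (3.1). It also gives (4.2), after enlarging $Q$ on a set of area $o_i(1)$. Finally, $x$ maps $\partial\Omega$ onto $S^3$ with area excess $O(w+a)$. This gives the bound on its mean. ∎

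## 5. Epsilon regularity

In this section we prove Theorem 1.3. Consider $\rho_j\to0$ and points $p_j$ that are either constant or converge to a regular point. Then $\delta\to0$. The rescaled spaces subconverge to a cone $C(Y)$, which is $\mathbb R^4$ in the second case.

Fix $w$, then $N_0$, then $T$. We write $o(1)$ for quantities vanishing in the iterated limit $\lim_j\lim_i$. Unless stated otherwise, constants may depend on $w,N_0,T$.

### 5.1. The competitor

Let $O=M\setminus\Omega_i$, and let $\mathcal C$ be the collar of $(\Sigma,\gamma)$. Insert the double of $\mathcal C$ along $\Sigma$:
$$M'=O\cup\mathcal C\cup\overline{\mathcal C}\cup\Omega_i.$$
Each handle together with its mirror image performs a surgery on a 2-sphere. So $M$ is recovered from $M'$ by surgeries on circles, which have codimension three. Such surgeries preserve positive scalar curvature [GL] and do not decrease a nonpositive Yamabe invariant [PY]. Hence $\sigma(M')\le\sigma(M)$.

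The conformal classes of the pieces match along the seams. Smooth the seams with errors $o_i(1)$ in $\mathcal Q$. Let $g'$ be the conformal metric with $R=-2b$. Write it as $\phi^2g^*$ on $O\cup\Omega_i$ and as $\psi^2\bar g$ on $\mathcal C$, so that $\psi=\zeta\phi/(1-K\delta)$ on $\Sigma$. By (2.1),
$$\mathcal Q_{M'}+b\operatorname{vol}(g')=-b\operatorname{vol}(g')\le-b\operatorname{vol}(g^*)+o_i(1).\tag{5.1}$$

Minimality of $\Omega_i$ and the coarea formula give
$$\int_\Sigma u\le\int_O|\nabla u|-hu\qquad(u\ge0),\tag{5.2}$$
and a similar inequality on $\Omega_i$. With (3.4) and (5.1), these show that for fixed $j$ the conformal factor is bounded in $L^4$. They also bound $\phi$ in $W^{1,2}$ and in $L^3(\Sigma)$. Thus $q$, and the exceptional part of $\Sigma$, contribute only $o_i(1)$.

The mirror collar contributes at least $-o_i(1)$, by (3.4). So does $\Omega_i$. Indeed $h\ge2$ on almost all of $\Sigma$, $b$ is small, and the $BV$ Sobolev inequality of $X$ gives
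$$\int_{\Omega_i}\phi^2\le C\int_{\Omega_i}|\nabla\phi|^2+C\int_\Sigma\phi^2+o_i(1).$$

Put
$$I_O=\int_O6|\nabla\phi|^2+b(\phi^2-1)^2,\qquad I_{\mathcal C}=\int_{\mathcal C}|\nabla\psi+\psi\mathbf n|^2+e\psi^2.$$
The boundary term of $O$ is $-6(1-K\delta)^{-1}\int_\Sigma\psi^2\,d\gamma$. So (5.1) becomes
$$I_O+cI_{\mathcal C}+b|\Omega_i|+b\int_{\mathcal C}\psi^4\le\frac{6K\delta}{1-K\delta}\int_\Sigma\psi^2+o_i(1).\tag{5.3}$$

We claim that $\int_\Sigma(\phi-1)^2\le CI_O+o_i(1)$. Apply (5.2) to a cutoff of $(\phi-1)^2$. Since $h\ge2$ for $d\le1+w/2$, it remains to estimate $\phi-1$ on $\{1+w/2\le d\le3\}$.

The space $X$ is almost conical about $p_j$ at all scales between $1$ and $c/r$. Each point of this annulus therefore starts an outward chain of balls in $\{d>1+w/3\}$, with geometrically increasing radii. By the Poincaré inequality, consecutive means at radius $s$ differ by at most $Cs^{-1}I_O^{1/2}$. The mean of $|\phi-1|$ on the last ball is at most $CI_O^{1/2}$. This proves the claim. Hence
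$$I_O+I_{\mathcal C}\le C\delta,\qquad b\big(\operatorname{vol}(g')-\operatorname{vol}(g^*)\big)\le C\delta.\tag{5.4}$$

### 5.2. A second limit

By (5.4), the metrics $g'$ in their original scale form an almost minimizing sequence at the scales $r_j$. We apply Section 2 to them, using the iterated ultrafilter, with $\kappa=0$. The chain argument shows that the exterior region $\{d>2\}$ lies in the new set $\Xi_0$.

By Proposition 2.2(3), functions can be restricted to the exterior, or extended from it by zero. The jumps created along stray parts of $\Sigma$ have mass $o_i(1)$. By [AH], the new Dirichlet form therefore agrees on $\{d>2\}$ with that of $(C(Y),c_X\mathcal H^4)$.

Lemma 2.3 now gives a four-dimensional $\mathrm{RCD}(0,4)$ component $X'$. It contains this exterior as an open, locally isometric subset, and
$$\lim_{s\to\infty}s^{-4}m(B_s)\ge c_X|Y|/4.\tag{5.5}$$

On $\mathcal C$ put $\varphi=e^{N_0t}\psi$, with $t$ constant on slabs and discarded cylinders. At height $s$ on the final cylinder put $\varphi=e^{N_0T+s}\psi$. Let $\eta=\eta(\varphi)$ equal $1$ on $[1-w/2,1+w]$ and be supported in $[1-w,1+2w]$. By (5.4) and Proposition 3.2, up to any bounded height on the final cylinder,
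$$\int|\nabla\min(\varphi,2)|^2+\int e\eta+\int|\operatorname{div}(\eta\mathbf n)|\to0.\tag{5.6}$$
Also $\eta\to1$ in measure on $\Sigma$. Let $\chi$ be an optimal representative of $1_{X'}$, localized to a neighborhood of this part of the collar. It has vanishing energy on $\operatorname{supp}\eta$, and tends to $1$ on $\Sigma$ by (5.2). So the flux of $\chi\eta\mathbf n$ through the time slices tends to $\lim\operatorname{vol}(\gamma)>0$.

**Lemma 5.1.** *On $[3T/4,T]$, some component $\Sigma^\circ$ of the flow converges smoothly to a unit space form $S^3/G$. On it and on its final cylinder, $\chi\to1$ and $\varphi$ tends to a constant $s_0\in[1-w,1+2w]$.*

*Proof.* Let $\mathcal G_\epsilon$ be the set of points $(y,t)$, with $T/2\le t\le3T/4$, whose $\epsilon$-ball has $\sec\ge-\epsilon^{-2}$ and volume at least $\epsilon^4$. We claim that $\lim\int_{\mathcal G_\epsilon}\chi\eta>0$ for some $\epsilon$.

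Suppose not. Let $x^1,x^2,x^3$ be optimal sequences whose limits have bounded gradient. We show that their Jacobian $J$ along the time slices, truncated at a large constant, tends weakly to zero when multiplied by $\chi\eta$.

Fix $s,v>0$. In each slice let $\rho(y)$ be the largest radius at most $s$ with $\sec\ge-\rho^{-2}$ on $B(y,\rho)$. Cover the slice with bounded overlap by balls $B=B(y,\rho(y)/10)$. Take a partition of unity $\beta_B$ with $|\nabla\beta_B|\le C/\rho$.

By (P1), the balls of volume at least $v\rho^3$ lie in some $\mathcal G_\epsilon$, so they are negligible. The other balls satisfy uniform doubling and Poincaré inequalities. By Lipschitz truncation, we may make the $x^k$ uniformly Lipschitz on them, changing $\chi\eta J$ on a set of vanishing total measure. The isoperimetric inequality in $\mathbb R^3$, applied to the images of the level sets of $\beta_B$, gives
$$\Big|\int\beta_BJ\Big|\le C\operatorname{vol}(B)^{1/3}\int|\nabla\beta_B|\le Cv^{1/3}\operatorname{vol}(B).$$
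By the Poincaré inequality, a test function of bounded energy can be replaced by its means on the balls, with total error $O(s)$. Letting $s,v\to0$ proves the weak convergence.

Almost everywhere on $X'$, some four such functions have independent gradients. So for every optimal $x$, the function $\langle\mathbf n,\nabla x\rangle$ is a combination of slice Jacobians. By Proposition 2.2(1), the coefficients converge strongly.

Let $\beta\ge0$ be a bump function on $(T/2,3T/4)$. It follows that $\beta(t)\chi\eta\mathbf n$ is asymptotically orthogonal to gradients of optimal sequences. By (5.6), it is also orthogonal to gradients of null sequences. Hence it is orthogonal to $\nabla t$. This contradicts the positive flux and proves the claim.

Now choose a time at which the slice integrals in (5.6) tend to zero and $\mathcal G_\epsilon$ carries a definite amount of $\chi\eta$. By (P1), some ball carrying a definite amount converges smoothly. On it $\chi\to1$, and $\varphi$ tends to a constant.

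By (5.6), $\nabla f$ and $E=\operatorname{Ric}+\nabla^2f-2\gamma$ tend to zero in $L^1$ after multiplication by a cutoff of vanishing energy. So the limit has $\operatorname{Ric}=2\gamma$. By (P1) and (P2), smooth convergence extends a definite distance further, and the same argument applies there. Repeating this shows that the whole component converges to a space form. The later times follow from continuity of the Ricci flow and (5.6). ∎

### 5.3. Proof of Theorem 1.3(1)

On the final cylinder over $\Sigma^\circ$ we have $\psi\to s_0e^{-N_0T-s}$. So $X'$ contains a punctured ball of the flat cone $\mathbb R^4/G$, of some radius $s_1$.

Extend the function $(s_1-|y|)_+$ on this ball by zero. The vertex has zero capacity, so the extension is 1-Lipschitz on $X'$. Hence small balls of $X'$ about the vertex are exactly the balls of the cone. By (3.3) and (4.1), their volume ratio is
$$|S^3/G|/4\le c_X|Y|/4.$$
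Together with (5.5), this forces equality in Bishop–Gromov. Thus $X'$ is a metric cone, and so $X'=(\mathbb R^4/G,\mathcal H^4)$. Since $X'$ contains the exterior of $(C(Y),c_X\mathcal H^4)$, we get $c_X=1$, and $Y$ is a smooth spherical space form. ∎

In particular singular points have density at most $1/2$, so the regular set is open. From now on $p_j$ converges to a regular point. Then $G$ is trivial, and $\Sigma^\circ$ carries all but $o(1)$ of the volume.

### 5.4. Proof of Theorem 1.3(2)

The fluxes of $\eta\mathbf n$ and $\varphi^2\eta\mathbf n$ are asymptotically conserved. Hence $\int_\Sigma\psi^2\to s_0^2\omega$.

Let $\lambda_t=\lambda_1(-4\Delta+R)$ on $\Sigma^\circ$. By (3.1) and (3.3), $\lambda_t\ge6$ for large $i$. Put $\ell'=N_0T+\ell$, and use Proposition 3.2(4) in the derivation of (5.3). We have
$$|\Omega_i|\ge\omega/4-o(1),\qquad\int_{\mathcal C}\psi^4\ge s_0^4e^{-4\ell'}\omega/4-o(1).$$
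Since $\sqrt{6\lambda_T}-6=(\frac12+o(1))(\lambda_T-6)$, we obtain
$$\lambda_T-6\le12K\delta-6r^2+C(K\ell'+w)\delta+o(\delta).\tag{5.7}$$
Here $C$ is universal, provided $\ell'\le1$.

Along the normalized flow,
$$\frac{d\lambda}{dt}=2\int|\operatorname{Ric}+\nabla^2f_1-2\gamma|^2e^{-f_1}+4(\lambda-6),$$
where $e^{-f_1/2}$ is the normalized first eigenfunction. So at some time in $[3T/4,T]$ this integral is $O(\delta)$.

The unit sphere is a nondegenerate zero of $\operatorname{Ric}+\nabla^2f_1-2\gamma$ modulo diffeomorphisms. Indeed, the linearization is positive on transverse traceless tensors, and a conformal kernel would require $4$ to be an eigenvalue of $-\Delta$. At that time $\gamma_t$ is therefore $O(\sqrt\delta)$-close in $W^{2,2}$ to a unit round metric.

The round metric is critical for $\lambda\operatorname{vol}^{2/3}$, and $\lambda_t=6+O(\delta)$. Hence
$$\operatorname{vol}(\Sigma^\circ,\gamma_t)\ge\omega-C\delta.\tag{5.8}$$
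We may choose this time in $[7T/8,T]$. By (3.3) and (4.1), $D(p,\rho)\le D\le C\delta$. The sequence was arbitrary, so (2) follows. ∎

### 5.5. Proof of Theorem 1.3(3)

By (3.3), (4.1) and (5.8),
$$\int_0^{7T/8}\!\!\int S+|\nabla f|^2\le C\delta,\tag{5.9}$$
and surgeries during this interval remove volume at most $C\delta$.

*Step 1: regularity at early times.* Let $\tau=\delta^{3/5}$. We claim that $\Sigma^\circ$ extends back to time $\tau$ without surgery, with
$$t\,|\operatorname{Ric}-2\gamma|\le(\delta t^{-3/2})^{1/4}\qquad(\tau\le t\le4T/5).\tag{5.10}$$
This bound makes all the metrics $(1+o(1))$-bi-Lipschitz to one another.

Suppose it holds from time $t$ on. By (P1), the flow extends to $[(1-c)t,t]$ with bounded geometry at scale $\sqrt t$. There, (3.2), the equation for $f$, and (5.9) give
$$\iint|E|^2+|\nabla^2f|^2\le C\delta/t.$$
So the mean square of $t|\operatorname{Ric}-2\gamma|$ on parabolic balls of size $c\sqrt t$ is at most $C\delta t^{-3/2}\le C\delta^{1/10}$. Interpolation with Shi's estimates gives (5.10) with room to spare. The same estimate starts the induction at $t=4T/5$. This proves the claim.

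*Step 2: a map to the sphere.* Evolve $x$ by the heat equation, using Lemma 3.1. For each unit $v\in\mathbb R^4$, the function $|\nabla\langle v,x\rangle|^2$ is a subsolution. Also $(\partial_t-\Delta)|x|^2=-2|dx|^2$, and $S$ is a supersolution. So (4.2) gives
$$\|dx\|^2\le1+C(a+\delta)+\delta^{100}S,\qquad|x|^2\ge1-\delta-Ct-C\delta^{100}S.$$
These inequalities survive the surgeries, where $S\approx R$ dominates all other terms.

At time $\tau$, parabolic estimates give $S\le\delta^{-10}$ on $\Sigma^\circ$. Put $\epsilon_1=a+\delta^{3/5}$. Then $x/|x|:\Sigma^\circ\to S^3$ is $(1+C\epsilon_1)$-Lipschitz.

We have
$$\frac d{dt}\int x=\int2\langle\nabla f,\nabla x\rangle-(S-Q+|\nabla f|^2)x.$$
By (5.9), the mean of $x/|x|$ is therefore $O(w)+o(1)$. A 1-Lipschitz self-map of $S^3$ with mean zero is an isometry, by the equality case of the Poincaré inequality. By compactness, our map has degree $\pm1$ when $w$ is small.

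*Step 3: the final slice.* As in [LT], run the harmonic map heat flow from $x/|x|$, coupled to $\gamma_t$. By the Bochner formula, its Lipschitz constant satisfies $\frac d{dt}L^2\le4L^4-4L^2$. So the flow exists up to time $T$. There it is $(1+C\epsilon_1)$-Lipschitz and has uniform bounds on all derivatives.

Its degree is $\pm1$, and $\operatorname{vol}(\gamma_T)\le\omega+C\delta$. Hence the pullback of the round metric is $C\epsilon_1$-close to $\gamma_T$ in $L^1$. By interpolation it is $C\epsilon_1^{9/10}$-close in $C^3$.

Since the round metric is critical for $\lambda\operatorname{vol}^{2/3}$, (4.1) now gives
$$\lambda_T-6\ge12K\delta-6r^2+4D-Cw\delta-O(\epsilon_1^{9/5})-o(\delta),$$
with $C$ independent of $w,N_0,T$. Here $\epsilon_1^{9/5}=o(\delta+a^{7/4})$. Comparing with (5.7), the terms $12K\delta-6r^2$ cancel:
$$4D\le C(w+K\ell')\delta+o(\delta+a^{7/4}).$$
Choose $w$ small, then $N_0$ large, then $T$ small. This proves (3). ∎

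## 6. Global convergence theorem

**Lemma 6.1.** *Suppose $D(p,\rho)\le C\rho^\alpha$ locally uniformly on the regular set, where $0<\alpha\le2$. Then the regular set is a manifold whose metric is $C^\beta$ in harmonic coordinates, for every $\beta<\alpha$. If $D=o(\rho^2)$ locally uniformly, the metric is smooth and $\operatorname{Ric}=-3g$.*

*Proof.* Let $\mathbf E=\mathbf{Ric}+3g\ge0$, with $\mathbf{Ric}$ the measure-valued Ricci tensor. On $B_\rho(p)$ solve $\Delta u=4u$ with boundary value $\cosh d$. The nonnegative measure $(4-\Delta)\cosh d$ has mass at most $C\rho^4D(p,2\rho)$. The $L^1$ gradient estimate for measure data therefore gives
$$\int_{B_{3\rho/4}}\big||\nabla u|^2-u^2+1\big|\le C\rho^6D(p,2\rho).$$
Bochner's formula reads
$$\tfrac12\Delta(|\nabla u|^2-u^2)=|\nabla^2u-ug|^2+\mathbf E(\nabla u,\nabla u).$$
Integrating against a cutoff bounds the mass of the right side on $B_{\rho/2}$ by $C\rho^4D(p,2\rho)$.

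Take differences of five such functions with centers in general position, and replace them by harmonic functions. At every small scale this gives a harmonic almost-splitting map $x_\rho$ with
$$\rho^{-2}\Big(\int_{B_\rho}|\nabla^2x_\rho|^2+\sum_k\mathbf E(\nabla x^k_\rho,\nabla x^k_\rho)(B_\rho)\Big)\le C\sup_{B_{C\rho}}D(\cdot,C\rho)+C\rho^4.\tag{6.1}$$
By the Poincaré inequality, the normalized frames $\nabla x_\rho$ are orthonormal up to an error $O(\rho^{\alpha/2})$ in mean square. Frames at consecutive scales differ by a rotation, up to the same error. Campanato iteration shows that the Gram matrix $g^{kl}$ of a fixed $x_\rho$ is Hölder continuous and everywhere close to the identity. So $x_\rho$ is a bi-Lipschitz chart, in which the metric is Hölder and $W^{1,2}$.

In this chart, (6.1) gives $\mathbf E(B_\rho)\le C\rho^{2+\alpha}$, and
$$\Delta g^{kl}=2\mathbf E^{kl}+O(1+|\partial g|^2).$$
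If $g\in C^\beta$, Caccioppoli's inequality shows that the right side has mass $O(\rho^{2+\min(2\beta,\alpha)})$ on $B_\rho$. Campanato's estimates then raise the exponent to any number below $\min(2\beta,\alpha)$. Iterating proves the first claim.

If $D=o(\rho^2)$, then $\mathbf E(B_\rho)=o(\rho^4)$ uniformly, so $\mathbf E=0$. Elliptic regularity gives smoothness. ∎

**Proof of Theorem 1.2.** Iterating Theorem 1.3(2) gives $D\le C\rho^\alpha$ on the regular set, for some $\alpha>0$. By Lemma 6.1 there are charts with $a(\rho)\le C\rho^\beta$ for every $\beta<\alpha$. When $\beta>1$ this uses a quadratic change of coordinates.

Theorem 1.3(3) then improves $\alpha$ to $3\alpha/2$ if this is less than $2$. Otherwise it gives $D=o(\rho^2)$. After finitely many steps, Lemma 6.1 shows that the regular set is smooth and Einstein.

Tangent cones are smooth away from their vertices, and singular points have density at most $1/2$. Hence singular points are isolated. By Anderson's ε-regularity theorem [An2], rescaled annuli about a singular point converge smoothly to flat annuli. The Gauss–Bonnet formula for Einstein metrics then bounds $\int|\operatorname{Rm}|^2$ on a punctured neighborhood. A noncollapsed Einstein metric with finite $L^2$ curvature on a connected punctured neighborhood extends as a smooth orbifold metric [BKN, §5]. Thus $X$ is a complete Einstein orbifold.

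An optimal representative of $1_X$ has vanishing energy. One of its superlevel sets $U_i$ therefore has $\operatorname{area}(\partial U_i)\to0$. Representatives of a countable separating family of Lipschitz functions define maps $U_i\to X$. The two convergence properties in Definition 1.1 hold by the construction of $\mathcal E$.

Sequences with $|u_i|+|\Delta u_i|\le1$ are optimal. So their Jacobians converge strongly, and the limits vanish off $X$. Thus $M\setminus U_i$ collapses. These assertions amount to countably many numerical limits along the ultrafilter, so they hold along a subsequence. ∎

**Proof of Corollary 1.4.** For (1), write the volume form of the target as a finite sum of terms $u^0\,du^1\wedge\dots\wedge du^4$. The pullback of one term has integral bounded away from zero.

Replace $u^1,\dots,u^4$ by optimal representatives of $e^{t\Delta}u^k$, and insert the cutoffs from Step 3 of Proposition 2.2. The gradient bounds are uniform for $t\le1$. Integration by parts therefore shows that the limit of the integral changes little when $t$ is small. So a limiting Jacobian is nonzero, and $X\ne\emptyset$.

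For (2), Rellich's theorem identifies $\Xi_0$ with $M$, with measure and Dirichlet form comparable to those of $g_1$. So $X$ is bi-Lipschitz to $M$ and has volume $V(M)$. It has no orbifold points, because $\mathbb R^4/G$ is not a topological manifold for nontrivial $G$ acting freely on $S^3$. ∎
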